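\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amssymb,amsmath,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{THMMAIN}{Theorem \ref{thm:main}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}
\title{Fractionally coloring graphs without odd holes:\\ a quasi-polynomial bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An odd hole is an induced cycle of odd length at least five. We prove that every graph with no odd hole and with clique number $k$ has fractional chromatic number at most $k^{O(\log k)}$. In particular, if such a graph has $n$ vertices, then it has a stable set of size $n/k^{O(\log k)}$ and a proper coloring with $k^{O(\log k)}\log n$ colors. The best previous bound on the fractional chromatic number was $2^{O(k\log^2 k)}$.
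\end{abstract}

\section{Introduction}
We consider finite simple graphs, and write $\chi(G)$, $\omega(G)$ and $\alpha(G)$ for the chromatic number, the clique number and the stability number of $G$. A \emph{hole} is an induced cycle of length at least four. A hereditary class is \emph{$\chi$-bounded} if $\chi$ is bounded on it by a function of $\omega$.

By the strong perfect graph theorem~\cite{CRST}, forbidding odd holes and their complements forces $\chi=\omega$. Gy\'arf\'as~\cite{Gy} conjectured that forbidding only odd holes, or only long holes, or only long odd holes, gives a $\chi$-bounded class. Choi, Kwon, and Oum~\cite{CKO} supported the last conjecture by proving $\chi$-boundedness for graphs that exclude a cycle as a pivot-minor. All three conjectures are now theorems~\cite{SS,CSS,CSSS}. How fast the chromatic number can grow is still unknown, even in the case closest to perfect graphs.

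\begin{question}[see Scott and Seymour~\cite{survey}]\label{q:poly}
Is the chromatic number of graphs without odd holes bounded by a polynomial in the clique number?
\end{question}

The following is known about a graph $G$ with no odd hole and with $\omega(G)=k$.
\begin{itemize}
\item Scott and Seymour~\cite{SS} proved that $\chi(G)\le 2^{2^{k+2}}$.
\item Chen, Hu, Wu, and Xu~\cite{CHWX} recently improved this to $\chi(G)\le 2^{4k(\log_2k)^2}$.
\item An open conjecture of Ho\`ang and McDiarmid~\cite{HM} would give $\chi(G)\le 2^{k-1}$.
\item The Erd\H{o}s--Hajnal property of the five-cycle~\cite{C5} gives $\max(\alpha(G),k)\ge |V(G)|^\tau$ for a constant $\tau>0$. This does not yield a stable set of linear size.
\end{itemize}
Much more is known when a path is forbidden. There are quasi-polynomial~\cite{SSS} and polynomial~\cite{Ng} bounds for the five-vertex path, and a quasi-polynomial bound for every path~\cite{paths}. For odd holes, we know of no earlier bound of the form $2^{o(k)}$, even for the ratio $|V(G)|/\alpha(G)$.

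The \emph{fractional chromatic number} $\chi_f(G)$ is the least $F$ such that some random stable set of $G$ contains each vertex with probability at least $1/F$. It lies between $|V(G)|/\alpha(G)$ and $\chi(G)$. Our main theorem nearly answers the fractional form of Question~\ref{q:poly}.

\begin{THMMAIN}
There is a constant $C$ such that for every integer $k\ge2$, every graph $G$ with no odd hole and with $\omega(G)\le k$ satisfies $\chi_f(G)\le k^{C\log k}$.
\end{THMMAIN}

Taking independent copies of the random stable set gives the following.

\begin{corollary}\label{cor:main}
Let $G$ be an $n$-vertex graph with no odd hole and with $\omega(G)\le k$, where $k\ge2$, and let $F=k^{C\log k}$.
\begin{enumerate}[\normalfont (i)]
\item For all nonnegative vertex weights, some stable set carries at least a $1/F$ fraction of the total weight. In particular, $\alpha(G)\ge n/F$.
\item For $0<\varepsilon<1$, all but at most $\varepsilon n$ vertices can be properly colored with $\lceil F\ln(1/\varepsilon)\rceil$ colors.
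\item $\chi(G)\le F\ln n+1$.
\end{enumerate}
\end{corollary}

We do not remove the factor $\ln n$ in (iii), and Question~\ref{q:poly} remains open.

As in~\cite{SSS}, we lose a polynomial factor each time the clique number drops by a constant factor. To achieve this we explore the graph at random and produce a sequence of stable sets, called pieces. Every vertex has a reasonable chance of lying in a piece, and a vertex of a piece has neighbors in only polynomially many earlier pieces. The exploration recurses into neighborhoods and may be nested $k$ deep, so a constant loss at each depth would give an exponential bound. We arrange that each depth costs only a factor $1-O(1/k)$.

Section~\ref{sec:prelim} collects definitions and the three results that we quote. In Section~\ref{sec:attached} we show that the pieces attached to a connected subgraph have small fractional chromatic number. Section~\ref{sec:main} describes the exploration and proves Theorem~\ref{thm:main}. Section~\ref{sec:discuss} discusses what is left open.

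\section{Preliminaries}\label{sec:prelim}
For a vertex set $X$, we write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $\omega(X)$ for $\omega(G[X])$. Two disjoint sets are \emph{complete} if all edges between them are present, and \emph{anticomplete} if none is. A set $X$ is a \emph{module} if every other vertex is complete or anticomplete to $X$. The length of a path is its number of edges. A \emph{cograph} is a graph with no induced path of length three. Cographs are perfect.

\begin{theorem}[Chudnovsky, Scott, Seymour, and Spirkl~\cite{C5}]\label{thm:c5}
There is $\tau>0$ such that every graph $G$ with no hole of length five satisfies $\max(\alpha(G),\omega(G))\ge|V(G)|^\tau$.
\end{theorem}

\begin{theorem}[Chudnovsky, Penev, Scott, and Trotignon~\cite{CPST}]\label{thm:subst}
If a hereditary class is $\chi$-bounded by a polynomial, then so is its closure under substitution.
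\end{theorem}

\subsection*{Even sets}
Let $A$ and $B$ be disjoint vertex sets. We say that $A$ is \emph{even over} $B$ if every induced path with non-adjacent ends in $A$ and interior in $B$ has even length. This property passes to subsets of $A$ and of $B$. The next lemma is the standard argument behind the contraction of even pairs~\cite{FU}.

\begin{lemma}\label{lem:even}
In a graph with no odd hole, let $P$ be a stable set that is even over $B$. Then $B\cap N(P)$ is even over $B\setminus N(P)$, and every nonempty clique in $B\cap N(P)$ has a common neighbor in $P$.
\end{lemma}
\begin{proof}
Take an induced path with non-adjacent ends in $B\cap N(P)$ and interior in $B\setminus N(P)$. If its ends have a common neighbor in $P$, then this vertex closes a hole. Otherwise, adding a neighbor in $P$ at each end gives an induced path with ends in $P$. In both cases the path is even.

If $x,y\in B$ are adjacent, then one of $N(x)\cap P$ and $N(y)\cap P$ contains the other, since otherwise $xy$ is the middle edge of an induced path of length three with ends in $P$. This proves the second assertion.
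\end{proof}

We use the following case of a lemma of Chen, Hu, Wu, and Xu.

\begin{lemma}[{\cite[Lemma 2.7]{CHWX}}]\label{lem:chwx}
In a graph $G$ with no odd hole, let $X$ and $Y$ be disjoint sets, each even over the other, with $\omega(X\cup Y)\le k$. Let $t\ge1$, and suppose that $N(y)\cap X$ contains a clique of size $t$ for every $y\in Y$. Then there are a graph $H$ with $\chi(H)\le(t+1)k$, cliques $Q_i\subseteq X$ of size $t$ for $i\in V(H)$, and nonempty sets $R(y)\subseteq V(H)$ for $y\in Y$, such that
\begin{itemize}
\item $y$ is complete to $Q_i$ for all $i\in R(y)$, and
\item if $i\in R(y)\setminus R(z)$ and $j\in R(z)\setminus R(y)$, then $yz\in E(G)$ if and only if $ij\in E(H)$.
\end{itemize}
\end{lemma}

In~\cite{CHWX} this is stated for the last three levels $X,Y,Z$ of a leveling in a graph with no odd hole, where $G[Z]$ is connected, $Y\subseteq N(Z)$, and $Y$ is even over $Z$. To obtain our case, add to $G[X\cup Y]$ a vertex $a$ with neighborhood $X$ and a vertex $b$ with neighborhood $Y$, and use the leveling $\{a\},X,Y,\{b\}$. A hole through exactly one of $a,b$ is even by hypothesis, and a hole through both has length six.

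\begin{corollary}\label{cor:chwx}
Under the hypotheses of Lemma~\ref{lem:chwx}, we can partition $Y$ into at most $(t+1)k$ classes, and choose a clique $K_y\subseteq N(y)\cap X$ of size $t$ for each $y\in Y$, so that every nonempty clique $Q$ within a class is complete to $K_y$ for some $y\in Q$.
\end{corollary}
\begin{proof}
Color $H$ properly. Choose $i(y)\in R(y)$, put $K_y=Q_{i(y)}$, and classify $y$ by the color of $i(y)$. Let $Q$ be a clique within a class, and let $I\subseteq V(H)$ be the corresponding color class. The sets $R(y)\cap I$ for $y\in Q$ form a chain. Take $y$ for which this set is smallest.
\end{proof}

\section{Coloring sets attached to a connected subgraph}\label{sec:attached}
This section proves the following proposition.

\begin{proposition}\label{prop:attached}
There is a constant $c$ with the following property. Let $k\ge2$ and $m\ge1$, and let $G$ be a graph with no odd hole and with $\omega(G)\le k$. Let $G[D]$ be connected, and let $S\subseteq N(D)$ be even over $D$. Suppose that $S$ is partitioned into stable sets, called pieces, and that every vertex of $D$ has neighbors in at most $m$ pieces. Then $\chi_f(G[S])\le(km)^c$.
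\end{proposition}

The use of minimal levelings, of adjacent vertices with the same parents, and of cographs comes from Scott and Seymour~\cite{SS}. The new difficulty is that a vertex of $S$ may have neighbors in many levels.

\subsection{A tree of shortest paths}
Fix $r\in S$. We call the vertices of $S\setminus(N(r)\cup\{r\})$ \emph{terminals}, and we assume that there is at least one. The \emph{level} of a vertex of $D\cup\{r\}$ is its distance from $r$ in $G[D\cup\{r\}]$. The level of a terminal is one more than the least level of its neighbors in $D$.

Every induced path from $r$ to a terminal with interior in $D$ is even. So terminals have even level. Moreover, on any shortest path of $G[D\cup\{r\}]$ starting at $r$, the first neighbor of a terminal has odd level.

For $i$ in decreasing order, choose a minimal set $M_i\subseteq D\cup\{r\}$ of vertices of level $i$ such that every vertex of $M_{i+1}$ and every terminal of level $i+1$ has a neighbor in $M_i$. Then $M_0=\{r\}$. We order $M_0,M_1,\ldots$ in turn. Once $M_i$ is ordered, the \emph{parent} of a vertex of $M_{i+1}$, or of a terminal of level $i+1$, is its first neighbor in $M_i$. We order $M_{i+1}$ so that vertices with earlier parents come first.

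This defines a tree rooted at $r$ whose leaves are the terminals. By minimality, every $q\in M_i$ has a \emph{private} child, whose only neighbor in $M_i$ is $q$. The \emph{leg} of a terminal $x$ is the tree path from $r$ to $x$, which is an induced path. Another terminal $y$ \emph{touches} $x$ if $y$ has a neighbor in the interior of the leg of $x$.

\begin{lemma}\label{lem:horizontal}
Let $q,q'\in M_i$ be adjacent, with $q$ before $q'$. Then every neighbor of $q$ in $M_{i-1}$ is adjacent to $q'$. In particular, $q$ and $q'$ have the same parent.
\end{lemma}
\begin{proof}
Suppose that $w\in M_{i-1}$ is adjacent to $q$ and not to $q'$. Follow the tree from $r$ to $w$, go to $q$ and then $q'$, and follow the tree down to a terminal. No child of $q'$ is adjacent to $q$, so this path is induced. Its length is odd, a contradiction. Thus the parent of $q'$ is not later than the parent of $q$, and by the choice of the order it is not earlier.
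\end{proof}

The \emph{branches} of two distinct terminals are the parts of their legs after the last common vertex.

\begin{lemma}\label{lem:junction}
Let $x,y$ be distinct terminals whose branches start at $q,q'$, of level $i$.
\begin{enumerate}[\normalfont (1)]
\item Suppose that $x,y$ are adjacent and neither touches the other. Then $q,q'\in M_i$, they have the same neighbors in $M_{i-1}$, and the edges between the branches are exactly $qq'$ and $xy$.
\item Suppose that $q,q'\in M_i$ are adjacent and neither is adjacent to the successor of the other on its branch. Then $x,y$ are adjacent, and the edges between the branches are exactly $qq'$ and $xy$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $q_j$ and $q'_j$ for the vertices of the two legs in $M_j$. Take the largest $j$ such that both exist and either they are adjacent or one is adjacent to the successor of the other. The value $j=0$ qualifies.

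Suppose that, say, $q_j$ is adjacent to the successor of $q'_j$. That successor is not $y$, because $y$ does not touch $x$. Going up from $x$ to $q_j$ and then down to $y$ gives an even path that closes an odd hole with $xy$. This is impossible, so $q_jq'_j$ is an edge and neither is adjacent to the successor of the other. The path used in Lemma~\ref{lem:horizontal} now shows, in both directions, that $q_j$ and $q'_j$ have the same neighbors in $M_{j-1}$. So they have the same parent, and $j=i$.

(2) Suppose that some edge $vv'$ between the branches differs from $qq'$ and $xy$, and choose it with the least sum of levels. The levels of $v$ and $v'$ have opposite parity. If both are in $D$, this follows from Lemma~\ref{lem:horizontal}. If one is a terminal, then the other is its first neighbor on a leg and has odd level. Hence $vv'$, $qq'$ and the branches form an induced odd cycle. By hypothesis it is not a triangle, a contradiction. Finally, the path from $x$ to $y$ through $qq'$ is odd, so $x$ and $y$ are adjacent.
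\end{proof}

\begin{lemma}\label{lem:cograph}
For every vertex $p$ of the tree, the children of $p$ in $D$ induce a cograph.
\end{lemma}
\begin{proof}
Suppose that such children form an induced path $q_1q_2q_3q_4$. From $q_i$, follow private children along a path $R_i$ to a terminal $z_i$. By privacy and Lemma~\ref{lem:horizontal}, the only possible edge between $R_i\setminus z_i$ and $R_j\setminus z_j$ is $q_iq_j$.

For $j\ne i$, write $j\to i$ if $z_j$ has a neighbor in $R_i\setminus z_i$, and let $v_{ji}$ be the first one. It has odd level, and by privacy its level is at least that of $z_j$. So $j\to i$ and $i\to j$ cannot both hold. If $q_iq_j$ is an edge, then by Lemma~\ref{lem:junction}(2) neither holds and $z_iz_j$ is an edge. For distinct $i,j,l$ with $j\to i$, we claim the following.
\begin{enumerate}[(a)]
\item If $q_l$ is adjacent to $q_j$ and not to $q_i$, then $l\to i$.
\item If $q_l$ is adjacent to $q_i$, then $q_l$ is adjacent to $q_j$.
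\end{enumerate}
If (a) fails, then $z_jv_{ji}\cdots q_i\,p\,q_l\cdots z_lz_j$ is an odd hole.

Suppose that (b) fails. Then $j\not\to l$, since otherwise $z_jv_{ji}\cdots q_iq_l\cdots v_{jl}z_j$ is an odd hole. The path $z_jv_{ji}\cdots q_iq_l\cdots z_l$ is odd, so $z_jz_l$ is an edge. Since $R_j$, $p$ and $R_l$ do not form an odd hole, we have $l\to j$. Now (a) gives $i\to j$, a contradiction.

By (b), the only possible arrows are $2\to4$ and $3\to1$. By (a), these imply $1\to4$ and $4\to1$ respectively, so there are no arrows. If $q_i,q_j$ are non-adjacent, then so are $z_i,z_j$, since otherwise $R_i$, $p$ and $R_j$ form an odd hole. Thus $z_1z_2z_3z_4$ is an induced path, and it forms an odd hole with $R_1$, $p$ and $R_4$.
\end{proof}

\subsection{Two kinds of edges}
We treat separately the edges in which one end touches the other and the edges in which neither does.

\begin{lemma}\label{lem:touch}
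For every terminal $x$, the terminals that are adjacent to $x$ and touch $x$ lie in at most $m+\max(k,m)^{1/\tau}$ pieces.
\end{lemma}
\begin{proof}
Let $q_0q_1\cdots q_\ell x$ be the leg of $x$, so $\ell$ is odd. The neighbors of $q_\ell$ lie in at most $m$ pieces. Let $U$ be the set of the other terminals in the statement. For $y\in U$, the first neighbor of $y$ on $q_0\cdots q_\ell$ has odd index. The last one, $q_j$, has even index, because $yq_j\cdots q_\ell xy$ is a hole.

We show that every nonempty stable set $I\subseteq U$ has a common neighbor among $q_1,\ldots,q_\ell$. Say that $y$ is \emph{on} at $i$ if it has a neighbor among $q_0,\ldots,q_i$ and the last of them has even index. All of $I$ is on at $\ell$. Let $i$ be least such that all of $I$ is on at $i$.

Suppose that $y\in I$ is not adjacent to $q_i$, and let $q_j$ be its last neighbor before $q_i$. Then $j$ is even, and some $y'\in I$ is not on at $j$. In particular $y'$ is not adjacent to $q_j$. Let $q_{j'}$ be its first neighbor after $q_j$, so $j'\le i$. The path $yq_j\cdots q_{j'}y'$ is induced, and hence $j'$ is even. So $y'$ has an earlier neighbor. The last of these has odd index less than $j$, and the subpath from it to $q_{j'}$ forms an odd hole with $y'$. Therefore $I$ is complete to $q_i$.

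Choose one vertex of $U$ from each piece that meets $U$. The chosen vertices contain no stable set of size $m+1$, so Theorem~\ref{thm:c5} bounds their number.
\end{proof}

By Lemma~\ref{lem:cograph}, we can color the vertices of the tree in $D$ with $k$ colors so that adjacent children of the same vertex get different colors. Fix such a coloring.

\begin{lemma}\label{lem:untouched}
There is an absolute constant $c'$ such that the following holds. Let $S'$ be a set of terminals whose parents all have the same color, such that no vertex of $S'$ touches an adjacent vertex of $S'$. Then $\chi(G[S'])\le k^{c'}$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the class of graphs whose vertices can be partitioned into a stable set and a set inducing a cograph. It is hereditary and satisfies $\chi\le\omega+1$. For a vertex $p$ of the tree, let $S'(p)$ be the set of vertices of $S'$ whose legs contain $p$. We prove, from the leaves up, that $G[S'(p)]$ is in the closure of $\mathcal C$ under substitution. The lemma then follows from Theorem~\ref{thm:subst}.

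Let $x,y\in S'$ have branches starting at $q,q'$. By Lemma~\ref{lem:junction},
\begin{equation}\label{eq:rule}
\parbox{0.85\textwidth}{$x$ and $y$ are adjacent if and only if $q$ and $q'$ are adjacent vertices of $D$ and neither is adjacent to the successor of the other.}
\end{equation}
Let $p\in M_{i-1}$, and let $q$ be a child of $p$. If $x,x'\in S'(q)$ are adjacent, then by Lemma~\ref{lem:junction}(1) the successors of $q$ on their legs have the same neighbors in $M_i$. So by \eqref{eq:rule}, every component of $G[S'(q)]$ is a module of $G[S'(p)]$. Choose one vertex from each such component, for all children $q$ of $p$. It suffices to show that the chosen vertices induce a graph in $\mathcal C$.

The chosen vertices of level at most $i+1$ form a stable set, by \eqref{eq:rule} and the assumption on colors. Call the other chosen vertices \emph{deep}. We show that they induce a cograph. Let $\Gamma$ be the graph induced by the children of $p$ in $D$. For a vertex $v$ of the tree of level $i+1$, let $A(v)=N(v)\cap V(\Gamma)$. We need three facts.

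First, let $v,v'$ be non-adjacent vertices of the tree of level $i+1$. Then all induced paths between them with interior in $M_{i-1}\cup M_i$ have the same parity. To see this, take the graph induced by $D$, $r$ and the terminals, and add a vertex $a$ adjacent to exactly the terminals. The set of terminals is even over $D\cup\{r\}$, so no odd hole is created. Now $v$ and $v'$ are joined by an induced path whose interior uses only their descendants and $a$. These vertices have no neighbors in $M_{i-1}\cup M_i$, and the fact follows.

Second, $A(v)$ is a module of $\Gamma$. Otherwise some $q_3\in V(\Gamma)\setminus A(v)$ is adjacent to $q_1\in A(v)$ and not to $q_2\in A(v)$. Let $v'$ be a private child of $q_3$. If $v,v'$ are adjacent, then $vq_2pq_3v'v$ is an odd hole. If not, then the paths $vq_1q_3v'$ and $vq_2pq_3v'$ contradict the first fact.

Third, if $v,v'\in M_{i+1}$ and $A(v)$ meets $A(v')$, then $A(v)\setminus A(v')$ is anticomplete to $A(v')\setminus A(v)$. Otherwise $v,v'$ are non-adjacent by Lemma~\ref{lem:horizontal}, and they are joined by induced paths of lengths two and three through $\Gamma$.

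For a deep vertex $x$, let $A_x=A(v)$, where $v$ is the vertex of level $i+1$ on its leg. By \eqref{eq:rule} and the last two facts, $A_x$ and $A_y$ are disjoint and complete when $x,y$ are adjacent. When $x,y$ are non-adjacent, $A_x$ and $A_y$ meet or are anticomplete.

Suppose that four deep vertices form an induced path, with sets $A_1,A_2,A_3,A_4$ in order. By Lemma~\ref{lem:cograph}, these sets are not pairwise disjoint. If $A_1$ meets $A_3$, or $A_2$ meets $A_4$, then there is an edge between $A_1$ and $A_4$. So in every case $A_1$ meets $A_4$. A vertex of $A_1\cap A_4$ is complete to $A_2\cup A_3$, and therefore $A_1$ meets $A_3$ and $A_2$ meets $A_4$. But $A_1\cap A_3\subseteq A_1\setminus A_4$ is complete to $A_2\cap A_4\subseteq A_4\setminus A_1$, contrary to the third fact.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:attached}}
\begin{proof}[Proof of Proposition~\ref{prop:attached}]
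We may assume that $S\neq\emptyset$. Choose $r$ uniformly from a fixed maximal clique of $G[S]$. Each vertex of $S$ is $r$ or a terminal with probability at least $1/k$. Let $N$ be the bound in Lemma~\ref{lem:touch}. Select each piece independently with probability $1/(2N)$, and choose one of the $k$ colors uniformly.

Let $S'$ consist of the terminals $x$ such that the parent of $x$ has the chosen color, the piece of $x$ is selected, and no selected piece contains a terminal that is adjacent to $x$ and touches $x$. Each terminal is in $S'$ with probability at least $1/(4Nk)$. Color $S'$ by Lemma~\ref{lem:untouched}, choose a color class uniformly, and add $r$. The resulting stable set contains each vertex of $S$ with probability at least $1/(4Nk^{c'+2})$.
\end{proof}

\section{Fractionally coloring graphs without odd holes}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for every integer $k\ge2$, every graph $G$ with no odd hole and with $\omega(G)\le k$ satisfies $\chi_f(G)\le k^{C\log k}$.
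\end{theorem}

Fix such $G$ and $k$. Call a set $X$ \emph{light} if $\omega(X)\le2k/3$, and let $\mu\ge1$ be such that $\chi_f(G[X])\le\mu$ for every light $X$. We will show that $\chi_f(G)\le k^{O(1)}\mu$. With $c$ from Proposition~\ref{prop:attached}, put
\[
m=2k^2,\qquad \gamma=(km)^{-c},\qquad R=1+\lceil\gamma^{-1}\ln(8k)\rceil,\qquad h=k(Rm+1),
\]
\[
\delta=\frac1{16kR},\qquad \eta=\frac1{8h},\qquad \sigma=\frac{\eta}{8k^3\mu}.
\]

\subsection{A random exploration}
An \emph{instance of depth $d$} is a pair $(T,W)$ of disjoint vertex sets such that
\begin{enumerate}[({I}1)]
\item $\omega(T)\le k-d$,
\item no induced path of length three has its ends in $T$ and its interior in $W$, and
\item $W$ is the union of $d$ sets, over each of which $T$ is even.
\end{enumerate}
Thus $(V(G),\emptyset)$ is an instance of depth $0$, and $T$ is empty at depth $k$.

The \emph{exploration} of $(T,W)$ returns a \emph{record}. This lists, in the order in which they arose, disjoint stable subsets of $T$, called \emph{pieces}, and some vertices of $W$, called \emph{hubs}.

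The exploration maintains a set $Z\subseteq T$ of \emph{active} vertices and a set $Y\subseteq W$ of \emph{watchers}. Initially $Z=T$ and $Y=W$. Whenever a watcher has no neighbor in $Z$, it is dropped from $Y$. We use two operations, where $\cB$ is a family of stable subsets of $T\setminus Z$.

\begin{description}
\item[Cut for $\cB$.] A watcher $y$ is declared a \emph{hub} if, for some $B\in\cB$, we have $y\in N(B)$ and $(N(y)\cap Z)\setminus N(B)$ is not light. We fix one such $B$ as the \emph{cause} of $y$. The hubs are recorded and leave $Y$. Next, a vertex $x\in Z$ is a \emph{port} if, for some $B\in\cB$, we have $x\notin N(B)$ and $x$ is adjacent to a remaining watcher in $N(B)$. The ports leave $Z$.
\item[Jump.] This may follow a cut for $\cB$. All vertices of $Z$ with a neighbor in a member of $\cB$ are \emph{discarded} from $Z$. Then a random stable set of the ports of that cut is drawn, as in Lemma~\ref{lem:ports} below.
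\end{description}

Cuts ensure that a watcher has neighbors in few pieces. Jumps are rare, and they give the ports their chance to lie in a piece.

The exploration runs in rounds, as long as $Z\neq\emptyset$. Each round starts with a stable set $P\subseteq T\setminus Z$ that is even over $Z\cup Y$. In the first round $P=\emptyset$. All coins are independent, and empty pieces are ignored.

\begin{enumerate}[Step 1.]
\item If $P$ has no neighbor in $Z\cup Y$, then remove a vertex $v$ from $Z$, record $\{v\}$ as a piece, and replace $P$ by $\{v\}$.
\item Cut for $\{P\}$. With probability $\delta$, jump, record the set drawn as a piece, and start a new round with it. Otherwise continue.
\item Let $T'=Z\cap N(P)$. Explore the instance $(T',(Z\setminus T')\cup Y)$ of depth $d+1$. We call this the \emph{subexploration}. Let $O$ be the set of its hubs that lie in $Z$, and remove $T'\cup O$ from $Z$. A vertex remaining in $Z$ is \emph{hit} if it has a neighbor in a piece of the subexploration.
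\item With probability $\delta$, do the following, and otherwise continue. Draw a pair $(J,O')$ as in Lemma~\ref{lem:hubs} below, and throw away the record of the subexploration. Record $J$ as a piece, cut for $\{J\}$, and jump. Toss a fair coin to choose between $O'$ and the set drawn in the jump. Record the chosen set as a piece, and start a new round with it.
\item Add to the record the family $\cB$ of pieces of the subexploration, together with its hubs that lie in $W$. These hubs leave $Y$. Cut for $\cB$. With probability $\delta$, jump, record the set drawn as a piece, and start a new round with it. Otherwise continue.
\item Discard from $Z$ every vertex that has now been hit $R$ times in this exploration. For each component $D$ of $G[Z\cup Y]$, draw a stable set $P_D\subseteq N(D)\cap\bigcup\cB$ that contains each vertex of $N(D)\cap\bigcup\cB$ with probability at least $\gamma$. Continue the exploration on the components one after another, starting on $D$ with $Z\cap D$, $Y\cap D$ and $P_D$.
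\end{enumerate}

We call $P_D$ a \emph{probe}. It consists of vertices of existing pieces and is not a new piece. The \emph{depth} of a piece or a cut is the depth of the exploration that makes it. Every new piece is followed at once by a cut for it. If the exploration stops, or Step~1 replaces the piece, then that cut would do nothing, and we regard it as made. Each round removes a vertex from $Z\cup Y$, so the exploration terminates.

We must check that the steps can be carried out. The next four lemmas do so, by induction on $k-d$ and on the number of rounds. In each of them we assume that all rounds so far have started with a set $P$ as required.

\begin{lemma}\label{lem:valid}
The pair in Step~3 is an instance of depth $d+1$, and at the end of Step~3 the set $T'$ is even over $Z\cup Y\cup O$. Consequently,
\begin{equation}\label{eq:E}
\text{at the start of a cut for $\cB$, every stable subset of $\textstyle\bigcup\cB$ is even over $Z\cup Y$.}
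\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:even}, every nonempty clique of $T'$ has a common neighbor in $P\subseteq T$, and $T'$ is even over $(Z\cup Y)\setminus N(P)$. This gives (I1) and (I3).

For (I2), consider the two inner vertices of an offending path. They are not both in $Y$, by (I2) for $(T,W)$. They are not both outside $N(P)$, by the previous paragraph. So one is in $Y\cap N(P)$ and the other is in $Z\setminus N(P)$. But the cut in Step~2 leaves no such edge.

For the same reason, all watchers in $N(P)$ are dropped when $T'$ is removed. So $Z\cup Y\cup O$ is then disjoint from $N(P)$, and $T'$ is even over it. This gives \eqref{eq:E} in Steps 4 and 5. In Step~2 it holds by the assumption on $P$.
\end{proof}

\begin{lemma}\label{lem:count}
The record of an exploration of $(T,W)$ has the following properties.
\begin{enumerate}[\normalfont (1)]
\item Every $y\in W$ has neighbors in at most $m$ pieces, where for a hub $y$ we count only the pieces made before $y$ is declared.
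\item Every vertex of a piece has neighbors in at most $h$ earlier pieces. Every vertex that is active at a cut declaring a hub of the record has neighbors in at most $h$ pieces made before that cut.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Pieces have at most $k$ different depths. Fix a depth $e$, and let $B_1,\ldots,B_s$ be the counted pieces of depth $e$ that contain a neighbor of $y$, in order. We show that $s\le2k$. Fix $i$, and let $X=N(y)\cap\bigcup_{j\ge i+2}B_j$. We claim that every nonempty clique in $X$ has a common neighbor in $B_i\cap N(y)$.

By inspection of the steps, a piece of depth $e$ consists of vertices that were active at depth $e$ after the cuts for all earlier pieces of depth $e$, except possibly the last one. So every $x\in X$ is active at depth $e$ at some time after the cut for $B_i$. Hence, when $B_i$ is made, $x$ is active in one of the nested explorations then running. Let $e(x)\le e$ be the depth of the innermost such exploration. The vertex $x$ is not waiting in another component from Step~6, because $y$ is adjacent both to $x$ and to a vertex of $B_i$.

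There is a cut of depth $e(x)$ whose family contains $B_i$. If $e(x)=e$, it is the cut for $B_i$. Otherwise it is made in Step~5, since $B_i$ is not thrown away. A vertex that becomes a port or a member of $O$ is never active again. So $x$ is active at this cut and does not become a port. Also $y$ is a watcher at this cut and does not become a hub. Therefore $x\in N(B_i)$. By \eqref{eq:E} and Lemma~\ref{lem:even}, $x$ has a neighbor in $B_i\cap N(y)$.

Let $x,x'\in X$ be adjacent, with $e(x')\le e(x)$. At the cut just considered, $x'$ is active or a watcher. Indeed, it has the active neighbor $x$. Also, the running explorations contain $B_i$ and are not thrown away, so if $x'$ were one of their hubs, it would later be in $O$. By \eqref{eq:E}, one of $N(x)\cap B_i$ and $N(x')\cap B_i$ contains the other. Thus, along a clique in $X$, the sets $N(x)\cap B_i\cap N(y)$ form a chain of nonempty sets. This proves the claim.

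Starting with a vertex of $B_s\cap N(y)$, apply the claim for $i=s-2,s-4,\ldots$. We get a clique of size $\lceil s/2\rceil$, so $s\le2k$.

(2) Follow the vertex $x$ through the at most $k$ nested explorations in which it is active. In each of them, at most $R$ completed subexplorations that are kept have a piece containing a neighbor of $x$. The vertex $x$ is a hub of none of these, so by (1) each contributes at most $m$ pieces. At most one piece made at this depth contains a neighbor of $x$, since $x$ is not active at this depth in any later round. The total is at most $k(Rm+1)=h$.
\end{proof}

In Step~6, no vertex of $D$ is a hub of the subexploration. So by Lemmas \ref{lem:valid} and \ref{lem:count}(1), Proposition~\ref{prop:attached} applies to $S=N(D)\cap\bigcup\cB$ and supplies $P_D$. The set $P_D$ is even over $D$, as the next round requires.

\subsection{Sampling ports and hubs}

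\begin{lemma}\label{lem:ports}
After a cut for $\cB$, there is a random stable set of ports that contains each port with probability at least $\sigma$, and that is always even over the set $Z\cup Y$ left by the jump.
\end{lemma}
\begin{proof}
For each port $x$, fix $B_x\in\cB$ and a watcher $y_x$ that make it a port, and fix $u_x\in B_x\cap N(y_x)$. Select each member of $\cB$ independently with probability $\eta$. Call $x$ \emph{good} if $B_x$ is selected, $x$ has no neighbor in a selected member, and $u_x$ has no neighbor in a selected member earlier than $B_x$. Either $|\cB|=1$, or Lemma~\ref{lem:count} applies to the subexploration that produced $\cB$. So $x$ is good with probability at least $\eta(1-\eta m-\eta h)\ge\eta/2$.

Let $X$ be the set of good ports, and put $A=\{y_x:x\in X\}$ and $U=\{u_x:x\in X\}$. Then $U$ is stable and anticomplete to $X$. By \eqref{eq:E} and Lemma~\ref{lem:even}, $A$ is even over $X$.

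Partition $X$ into at most $k$ parts, according to a set in (I3) that contains $y_x$. Each part and the corresponding subset of $A$ are even over each other. By Corollary~\ref{cor:chwx} with $t=1$, we can partition $X$ into at most $2k^2$ classes so that every nonempty clique within a class has a common neighbor $y_x\in A$. Such a clique is anticomplete to $B_x$, and $y_x$ is not a hub, so the clique is light. Thus every class is light. Choose a class uniformly, and in it a random stable set that contains each vertex with probability at least $1/\mu$. Each port is chosen with probability at least $\sigma$.

Let $Z^*$ and $Y^*$ be the sets left by the jump. It remains to show that $X$ is even over $Z^*\cup Y^*$. A watcher with a neighbor in a member of $\cB$ is a hub or has no neighbor in $Z^*$. So $U$ is anticomplete to $Z^*\cup Y^*$, and $A$ is disjoint from $Y^*$ and anticomplete to $Z^*$. If $y_x\in A$ had a neighbor $y\in Y^*$, then for a neighbor $z\in Z^*$ of $y$ the path $u_xy_xyz$ would contradict (I2). Hence $A\cup U$ is anticomplete to $Z^*\cup Y^*$.

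Take an induced path with non-adjacent ends $x,x'\in X$ and interior in $Z^*\cup Y^*$. If $x,x'$ have a common neighbor in $A$, then it closes a hole, so the path is even. Otherwise $y_x$ and $y_{x'}$ are non-adjacent by (I2), and adding them gives an induced path with ends in $N(U)$ and interior outside $N(U)$. This path is even by \eqref{eq:E} and Lemma~\ref{lem:even}.
\end{proof}

\begin{lemma}\label{lem:hubs}
At the end of Step~3, there is a random pair $(J,O')$ of stable sets such that $J$ lies in the union of the pieces of the subexploration, $O'\subseteq O\cap N(J)$, and each vertex of $O$ is in $O'$ with probability at least $\sigma$. The set $O'$ is even over the set $Z\cup Y$ left by the jump in Step~4.
\end{lemma}
\begin{proof}
All pieces in this proof belong to the record of the subexploration. Let $t=\lfloor2k/3\rfloor+1$. Group the vertices of $O$ by the cut that declared them and by their cause. Consider a group with cause $B$, and let $X$ be the set of vertices outside $N(B)$ that were active at that cut. Since $X\subseteq T'$, the set $X$ is even over the group by Lemma~\ref{lem:valid}. The group is even over $X$ by \eqref{eq:E} and Lemma~\ref{lem:even}. Corollary~\ref{cor:chwx} therefore splits the group into at most $(t+1)k$ numbered classes, and gives each member $y$ a clique $K_y\subseteq N(y)\cap X$ of size $t$.

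The \emph{label} of $y\in O$ consists of its class number, the depth of the cut that declared it, and whether its cause is a probe. There are at most $2k\cdot(t+1)k\le4k^3$ labels. Choose a neighbor $u_y$ of $y$ in its cause, and let $\pi_y$ be the piece containing $u_y$.

We note that adjacent $y,y'\in O$ with the same label and with $\pi_y=\pi_{y'}$ lie in the same group. Indeed, at a given depth a piece belongs to the family of at most one cut. The probes at that depth that meet the piece come from a single application of Step~6. Watchers in different components of that step are non-adjacent.

Select each piece independently with probability $\eta$. Say that a selected piece other than $\pi_y$ is a \emph{rival} of $y$ if it was made before $y$ was declared. Call $y$ \emph{good} if $\pi_y$ is selected and
\begin{itemize}
\item $u_y$ has no neighbor in a selected piece earlier than $\pi_y$,
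\item $y$ has no neighbor in a rival, and
\item at least half of the vertices of $K_y$ have no neighbor in a rival.
\end{itemize}
By Lemma~\ref{lem:count} and Markov's inequality, these three conditions fail with probability at most $\eta h$, $\eta m$ and $2\eta h$ respectively. They do not depend on whether $\pi_y$ is selected. So $y$ is good with probability at least $\eta/2$. The set $J=\{u_y:y\text{ is good}\}$ is stable.

We claim that the good vertices with a given label form a light set. Let $Q$ be a nonempty clique of such vertices, and choose $y_0\in Q$ declared as late as possible. Let $Q_0=\{y\in Q:\pi_y=\pi_{y_0}\}$. This set lies in one class of one group, so it is complete to $K_z$ for some $z\in Q_0$. Let $K$ be the set of vertices of $K_z$ with no neighbor in a rival of $z$.

If $y\in Q\setminus Q_0$, then $\pi_y$ is a rival of $z$, so $u_y$ is anticomplete to $K\cup\{z\}$. If $y$ had a non-neighbor $v\in K$, then $u_yyzv$ would be an induced path, although $T'$ is even over $O$. Hence $Q$ is complete to $K$, and $|Q|\le k-t/2<2k/3$. This proves the claim.

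Choose a label uniformly. Let $O'$ be a random stable set of the good vertices with this label, containing each with probability at least $1/\mu$. Each vertex of $O$ is in $O'$ with probability at least $\sigma$.

Finally, $J$ is even over $Z\cup Y\cup O$ by Lemma~\ref{lem:valid}. After the cut for $\{J\}$ and the jump, no vertex of $Z\cup Y$ has a neighbor in $J$. The last assertion follows from Lemma~\ref{lem:even}.
\end{proof}

Thus every round starts with a set $P$ as required, and the exploration is well defined.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{lemma}\label{lem:chance}
In the exploration of an instance $(T,W)$ of depth $d$, every $x\in T$ lies in a piece of the record with probability at least
\[
p_d=\Bigl(1-\frac1{2k}\Bigr)^{k-d}\,\frac{\delta\sigma}2 .
\]
\end{lemma}
\begin{proof}
We use induction on $k-d$. There is nothing to prove if $d=k$. Since $x$ eventually leaves $Z$, one of the following happens at depth $d$. Consider the first that does.
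\begin{enumerate}[(a)]
\item $x$ is chosen in Step~1, becomes a port, or belongs to $O$.
\item $x$ is active and has a neighbor in $P$ at the start of Step~2.
\item $x$ is discarded in Step 4, 5 or 6.
\end{enumerate}

Condition on the history up to that moment. In case (a), $x$ is put in a piece with probability at least $\delta\sigma/2\ge p_{d+1}$, by Lemmas \ref{lem:ports} and \ref{lem:hubs}. In case (b), the subexploration is run and its record is kept with probability $(1-\delta)^2$, and these two coins are independent of its outcome. So $x$ lies in a piece with probability at least $(1-\delta)^2p_{d+1}$.

Case (c) can occur only in a round in which $x$ is hit. There are at most $R$ such rounds, and in each the probability of a jump in Step 4 or 5 is at most $2\delta$. Suppose that $x$ is hit and is still active when the probes are drawn. Then with probability at least $\gamma$ it has a neighbor in the probe of its component, and (b) occurs in the next round on that component. So $x$ is hit $R$ times with probability at most $(1-\gamma)^{R-1}$. Altogether, (c) has probability at most
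\[
2\delta R+(1-\gamma)^{R-1}\le\frac1{4k}.
\]
Hence $x$ lies in a piece with probability at least $(1-\frac1{4k})(1-\delta)^2p_{d+1}\ge p_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Explore $(V(G),\emptyset)$. By Lemma~\ref{lem:chance}, each vertex lies in a piece with probability at least $p_0\ge\delta\sigma/4$. Select each piece independently with probability $\eta$. Keep the vertices of the selected pieces that have no neighbor in an earlier selected piece. They form a stable set. By Lemma~\ref{lem:count}(2), a vertex of a piece is kept with probability at least $\eta(1-\eta h)\ge\eta/2$. Therefore
\[
\chi_f(G)\le\frac8{\delta\sigma\eta}=\frac{64k^3}{\delta\eta^2}\,\mu\le k^{C_0}\mu
\]
for an absolute constant $C_0$.

Let $f(k)$ be the supremum of $\chi_f$ over graphs with no odd hole and with clique number at most $k$. Then $f(1)=1$, and we have shown that $f(k)\le k^{C_0}f(\lfloor2k/3\rfloor)$ for $k\ge2$. Iterating $O(\log k)$ times proves the theorem.
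\end{proof}

\section{Further discussions}\label{sec:discuss}
The bound in Theorem~\ref{thm:main} cannot be made linear. A standard example is the $j$th lexicographic power of the complement of the seven-cycle. It has no odd hole, $7^j$ vertices, stability number $2^j$ and clique number $k=3^j$. So its fractional chromatic number is more than $k^{1.14}$. We do not know whether the factor $\log k$ in the exponent is needed. It enters only through the final iteration, since the step from $2k/3$ to $k$ costs a polynomial factor.

By Corollary~\ref{cor:main}(iii), a graph with no odd hole satisfies $\chi\le k^{O(\log k)}$ whenever it has at most $\exp(k^{O(\log k)})$ vertices. Our proof does not give this for larger graphs. Each random choice changes the later course of the exploration, and we do not see how to cover all vertices with a number of outcomes that depends only on $k$ and is quasi-polynomial.

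It is also natural to ask for a quasi-polynomial bound on $\chi_f$ in Gy\'arf\'as's other two classes, where only long holes or only long odd holes are forbidden. Our argument uses the absence of short odd holes from Lemma~\ref{lem:even} onwards, so this would need further ideas.

\end{document}
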